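\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\cent}{\operatorname{Cent}}
\newcommand{\Hyp}{\operatorname{Hyp}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Centralizers in Cremona groups of arbitrary rank}
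\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a birational transformation of a $d$-dimensional variety that is loxodromic on the $\CAT(0)$ cube complex of Lonjou and Urech. We show that its centralizer is virtually $\langle f\rangle\times H$, where $H$ fixes a non-constant rational function. The centralizer is therefore virtually cyclic if $f$ preserves no fibration, which answers a question of theirs in every dimension and characteristic. We also treat transformations that may fix a vertex: if the dynamical degrees of $f$ are strictly log-concave, its centralizer is an extension of $\Z^r$ by an algebraic group, with the optimal bound $r\leq d-1$. Finally, a very general complex Cremona transformation of any rank commutes only with its own powers.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a variety of dimension $d\geq 2$ over an algebraically closed field $k$ and let $\Bir(X)$ be its group of birational transformations. For $X=\p^d$ this is the Cremona group of rank $d$. Building on work of Serge Cantat and Yves Cornulier \cite{CC}, Anne Lonjou and Christian Urech made $\Bir(X)$ act on a $\CAT(0)$ cube complex $\CC^0(X)$ \cite{LU}. An element fixes a vertex exactly when it is \emph{pseudo-regularizable}, that is, conjugate to a self-map of some variety that is an isomorphism in codimension one. All other elements are loxodromic.

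We call $f\in\Bir(X)$ \emph{primitive} if it does not permute the fibers of any dominant rational map $X\dashrightarrow Y$ with $0<\dim(Y)<d$. One of the main results drawn from the action on $\CC^0(X)$ is \cite[Theorem~1.6]{LU}: in characteristic zero, if $f$ is primitive and not pseudo-regularizable, then its centralizer $\cent(f)$ has a finite index subgroup $\langle f\rangle\times H$ with $H$ a torsion group. The authors ask whether $H$ is finite, as it is for surfaces (\cite{Ca11}, \cite{BC}), and whether the assumption on pseudo-regularizability can be loosened.

In this article we answer the first question, by a theorem that needs neither primitivity nor characteristic zero. Towards the second, we replace the assumption on pseudo-regularizability by a numerical condition. Unless stated otherwise, the characteristic of $k$ is arbitrary.

\subsection{Centralizers of loxodromic elements}

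\begin{theorem}\label{thm:lox}
Assume that $f\in\Bir(X)$ is not pseudo-regularizable. Then there exist a finite index subgroup $\langle f\rangle\times H$ of $\cent(f)$ and a dominant rational map $\pi\colon X\dashrightarrow Y$ with $\dim(Y)>0$ such that
\begin{enumerate}
\item $\pi h=\pi$ for all $h\in H$;
\item $\pi f=f_Y\pi$ for some $f_Y\in\Bir(Y)$ of infinite order.
\end{enumerate}
In particular, if $f$ is primitive, then $H$ is finite and $\langle f\rangle$ has finite index in $\cent(f)$.
\end{theorem}

The proof in \cite{LU} applies the theorem on invariant hypersurfaces (\cite{Ca10}, \cite{BMT}) to one element of $H$ at a time, which gives no information on elements of finite order. We start from the same orbits of hypersurfaces, but view $k(X)^\times$ as a module over $\Z[f^{\pm1}]$. This produces one function that is invariant under all of $H$.

\subsection{Transformations with simple spectrum}
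Let $\lambda_0,\dots,\lambda_d$ be the dynamical degrees of $f$. The \emph{exponents} $\mu_p=\lambda_p/\lambda_{p-1}$ satisfy $\mu_1\geq\dots\geq\mu_d$. We say that $f$ has \emph{simple spectrum} if they are distinct.

\begin{theorem}\label{thm:simple}
Assume that $f\in\Bir(X)$ has simple spectrum. Then there is an exact sequence
\[
1\longrightarrow N\longrightarrow\cent(f)\longrightarrow\Z^r\longrightarrow 1,\qquad 1\leq r\leq d-1,
\]
where $N$ is an algebraic group whose general orbits have dimension at most one. If $f$ is primitive, or if no exponent equals $1$, then $N$ is finite.
\end{theorem}

Here $f$ may be regularizable; for instance, it may be a polynomial automorphism or a monomial map. The bound $d-1$ is attained by primitive Cremona transformations for every $d$. For a primitive $f$ satisfying the hypothesis of neither theorem, the centralizer may contain a non-abelian free group (see Section~\ref{sec:further}).

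For surfaces, simple spectrum means $\lambda_1>1$, and Theorem~\ref{thm:simple} is due to Serge Cantat and J\'er\'emy Blanc (\cite{Ca11}, \cite{BC}). The bound $d-1$ is modelled on the theorem of Tien-Cuong Dinh and Nessim Sibony on abelian groups of automorphisms of K\"ahler manifolds \cite{DS}. In our setting there is no finite dimensional cohomology group to act on, and commutativity modulo $N$ is part of the conclusion.

\subsection{General Cremona transformations}
Theorem~\ref{thm:lox} leads to the birational analogue of Stephen Smale's prediction that a typical diffeomorphism commutes only with its powers.

\begin{theorem}\label{thm:general}
Let $\sigma\in\Bir(\p^d_\C)$ be any transformation of degree at least $2$. For all $A$ outside a countable union of proper Zariski closed subsets of $\PGL_{d+1}(\C)$, the centralizer of $A\sigma$ in $\Bir(\p^d_\C)$ is generated by $A\sigma$.
\end{theorem}

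\subsection{Regularization results}
Infinite abelian groups do not have property FW, so the regularization theorem for such groups in \cite{LU} does not apply to them. Theorem~\ref{thm:lox} identifies the only obstruction to their pseudo-regularization.

\begin{corollary}\label{cor:abelian}
Let $G\subset\Bir(X)$ be a finitely generated abelian group.
\begin{enumerate}
\item Either $G$ is pseudo-regularizable, or there is a $G$-equivariant dominant rational map $X\dashrightarrow Y$ such that the image of $G$ in $\Bir(Y)$ is infinite and virtually cyclic.
\item If no non-trivial element of $G$ is pseudo-regularizable, then $G$ has rank at most $d-1$. In characteristic zero this bound is attained on $\p^d$.
\end{enumerate}
\end{corollary}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects what we need about the cube complex, invariant hypersurfaces and degrees. Theorem~\ref{thm:lox} and Corollary~\ref{cor:abelian} are proved in Section~\ref{sec:lox}, Theorem~\ref{thm:simple} in Section~\ref{sec:simple}, and Theorem~\ref{thm:general} in Section~\ref{sec:general}. We do not describe the centralizers of pseudo-regularizable transformations with a repeated exponent. Section~\ref{sec:further} contains examples and a question about this remaining case.

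\section{Preliminaries}\label{sec:prelim}

We may assume that $X$ is normal and projective, and we write $K=k(X)$. The group $\Bir(X)$ acts on $K$ by $g\cdot u=u\circ g^{-1}$. A transformation is primitive if and only if every invariant subfield $k\subset K'\subset K$ has transcendence degree $0$ or $d$.

\subsection{The cube complex}\label{subsec:cube}
We regard the set $\Hyp(X)$ of irreducible hypersurfaces of $X$ as a set of divisorial valuations of $K$. The group $\Bir(X)$ acts on divisorial valuations by $(gv)(g\cdot u)=v(u)$. The symmetric difference of $\Hyp(X)$ and $g\Hyp(X)$ is finite, and its cardinality is the distance by which $g$ moves the base vertex of $\CC^0(X)$. We use the complex through the following criterion.

\begin{proposition}[{\cite{CC}, \cite[Section~4.6]{LU}}]\label{prop:criterion}
A subgroup $G\subset\Bir(X)$ is pseudo-regularizable if and only if $|\Hyp(X)\,\triangle\,g\Hyp(X)|$ is bounded for $g\in G$.
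\end{proposition}

Fix $f\in\Bir(X)$ and let $v$ be a divisorial valuation with infinite $f$-orbit. The sequence $(f^nv)_{n\in\Z}$ enters or leaves $\Hyp(X)$ only finitely often. We define the \emph{type} of $v$ as the number of ends of this sequence that lie in $\Hyp(X)$, so it is $0$, $1$ or $2$. All but finitely many $f$-orbits are contained in $\Hyp(X)$ or disjoint from it. This has the following consequences.
\begin{itemize}
\item There are finitely many orbits of type $1$, finitely many valuations of type $0$ in $\Hyp(X)$, and finitely many valuations of type $2$ outside $\Hyp(X)$.
\item There is an orbit of type $1$ if and only if $f$ is not pseudo-regularizable. Indeed, such an orbit makes the distances in Proposition~\ref{prop:criterion} unbounded, and if there is none, then $\Hyp(X)$ differs from an $f$-invariant set by a finite set.
\end{itemize}
Changing $\Hyp(X)$ by a finite set does not change which ends it contains. Hence $\cent(f)$ preserves the types and, for an orbit of type $1$, the direction of the end that lies in $\Hyp(X)$.

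\subsection{Invariant hypersurfaces}
The class group of a normal variety over a finitely generated field is finitely generated, by the theorems of Mordell--Weil--N\'eron and N\'eron--Severi (see \cite{Ka}). The next two lemmas are versions of the results of \cite{Ca10}, \cite{BRS} and \cite{BMT}. We recall the argument, since we need it in every characteristic. A divisor is called invariant if it is invariant as a formal sum of valuations.

\begin{lemma}\label{lem:invariant}
Let $G\subset\Bir(X)$ be finitely generated. Let $D_1,D_2,\dots$ be non-zero effective $G$-invariant divisors, no two with a common component, and assume that $X$ and all the $D_i$ are defined over one finitely generated field. Then there is a non-constant $G$-invariant function whose divisor is a linear combination of the $D_i$.
\end{lemma}

\begin{proof}
The functions $u$ whose divisor is a combination of the $D_i$ form a group of infinite rank modulo $k^\times$. For each generator $g$ of $G$, the divisor of $(g\cdot u)/u$ is supported on the finite set $\Hyp(X)\setminus g\Hyp(X)$. So $(g\cdot u)/u$ is constant for all $g\in G$ and all $u$ in a subgroup of infinite rank. In this subgroup, choose $u_0,\dots,u_d$ with linearly independent divisors. They are algebraically dependent, so the monomials in the $u_i$ are linearly dependent eigenvectors of $G$. Two of these monomials therefore have the same character, and their quotient is the required function.
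\end{proof}

\begin{lemma}\label{lem:periodic}
If $K^f=k$, then $\Hyp(X)$ contains only finitely many $f$-periodic valuations.
\end{lemma}

\begin{proof}
Otherwise infinitely many finite orbits are contained in $\Hyp(X)$. Let $k_0$ be a finitely generated field of definition of $X$ and $f$. If one of these orbits is not defined over $\overline{k_0}$, it spreads out to a non-constant family of invariant divisors over $\overline{k_0}$. So in any case infinitely many of them are defined over $\overline{k_0}$. Summing over Galois conjugates, and multiplying by a power of the characteristic if it is positive, we obtain infinitely many invariant divisors over $k_0$ without common components. Lemma~\ref{lem:invariant} then contradicts $K^f=k$.
\end{proof}

\subsection{Degrees}\label{subsec:degrees}
Fix a very ample class $L$ on $X$. For $g\in\Bir(X)$, the pull-back $g^*L$ is a big and nef class on a model that resolves $g$. Intersection numbers are computed on a common model and are invariant under $\Bir(X)$. Put
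\[
\deg_p(g)=(g^*L)^p\cdot L^{d-p},\qquad\text{so that}\quad \deg_p(g)=\deg_{d-p}(g^{-1}).
\]
The limits $\lambda_p=\lim_n\deg_p(f^n)^{1/n}$ exist and form a log-concave sequence with $\lambda_0=\lambda_d=1$ (\cite{Da}, \cite{Tr}). We will use three standard facts.

\begin{itemize}
\item If $f$ permutes the fibers of $X\dashrightarrow Y$, then its exponents, counted with multiplicity, are those of the induced map on $Y$ together with the relative exponents along the fibers. The latter all equal $1$ if the iterates of $f$ have bounded degree on the general fiber. This is the \emph{product formula} (\cite{DN}, \cite{Da}, \cite{Tr}).
\item The graphs of the elements of $\cent(f)$ with $\deg_1$ below a given bound form a constructible subset of a Chow variety, hence finitely many irreducible families. In such a family, $\deg_p$ can only drop under specialization.
\item By Andr\'e Weil's regularization theorem, a subgroup of $\Bir(X)$ of bounded degree is Zariski dense in an algebraic group that acts faithfully on a birational model of $X$ (\cite{We}, see also \cite{Ca14}).
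\end{itemize}

\section{Centralizers of loxodromic elements}\label{sec:lox}

In this section $f$ is not pseudo-regularizable. We consider $K^\times$ as a module over $R=\Z[t^{\pm1}]$, where $t$ acts as $f$. The group $\cent(f)$ acts on it by automorphisms of $R$-modules.

\subsection{The torsion submodule}
Let $T\subset K^\times$ be the submodule of elements killed by some non-zero element of $R$.

\begin{lemma}\label{lem:torsion}
A function $u\in K^\times$ lies in $T$ if and only if $v(u)=0$ for all valuations $v$ of type $1$ or $2$.
\end{lemma}

\begin{proof}
Let $v$ be of type $1$ or $2$. The sequence $a_n=(f^nv)(u)$ vanishes on a half-line, because the divisor of $u$ on $X$ has finitely many components. If $\sum q_it^i\neq0$ kills $u$, then $\sum q_ia_{n-i}=0$ for all $n$, and so the whole sequence vanishes.

Conversely, assume that $v(u)=0$ for all $v$ of type $1$ or $2$. A component of the divisor of $f^n\cdot u$ on $X$ is then of type $0$, or belongs to a finite orbit that meets the divisor of $u$, or belongs to a finite orbit that is only partly contained in $\Hyp(X)$. This leaves finitely many possibilities, independently of $n$. Hence the $f^n\cdot u$ generate a finitely generated subgroup of $K^\times/k^\times$. If $Q$ is the characteristic polynomial of $f$ on this group, then $(t-1)Q$ kills $u$.
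\end{proof}

Note that this proof is valid for every birational transformation.

\begin{lemma}\label{lem:exponent}
There is a non-zero $P\in R$ that kills all of $T$.
\end{lemma}

\begin{proof}
Let $F\subset K$ be the subfield of $f$-periodic functions. It is algebraically closed in $K$. It is also finitely generated over $k$, so $F=K^{f^m}$ for some $m\geq1$. A field is separable over the fixed field of any group of automorphisms, hence $K/F$ is regular. Thus $K\otimes_F\overline F$ is the function field of a normal projective variety $X'$ over $\overline F$, on which $f^m$ acts with fixed field $\overline F$.

Every element of $T$ is also a torsion element over $\Z[t^{\pm m}]$. By Lemma~\ref{lem:torsion} applied to $X'$ and $f^m$, its divisor on $X'$ is supported on hypersurfaces that are periodic or of type $0$. By Lemma~\ref{lem:periodic} there are finitely many of those, so $T/F^\times$ is a free abelian group of finite rank. If $Q$ is the characteristic polynomial of $f$ on this group, we can take $P=(t^m-1)Q$.
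\end{proof}

\subsection{Stabilizers of hyperplanes}
A valuation of type $1$ corresponds to a hyperplane of $\CC^0(X)$ crossed by the axes of $f$.

\begin{proposition}\label{prop:function}
Let $E$ be a valuation of type $1$ and let $H$ be its stabilizer in $\cent(f)$. Then $\langle f\rangle\times H$ has finite index in $\cent(f)$, and there is a non-zero function $\varphi\in K^H$ with $E(\varphi)\neq0$.
\end{proposition}

\begin{proof}
Put $E_n=f^nE$. All the $E_n$ have stabilizer $H$, and $f$ preserves $K^H$. So it is enough to find $\varphi\in K^H$ with $E_n(\varphi)\neq0$ for some $n$. Replacing $f$ by $f^{-1}$ if necessary, and $E$ by some $E_n$, we may assume that $E_n\in\Hyp(X)$ for all $n\geq0$.

The group $\cent(f)$ permutes the finitely many orbits of type $1$, and an element preserving one of them acts on it as a power of $f$. The stabilizer of the orbit of $E$ is thus $\langle f\rangle\times H$, which proves the first claim. Let $H_0$ be the normal subgroup of $\cent(f)$ fixing every valuation of type $1$. The quotient $\cent(f)/H_0$ embeds in a group $\Z^s\rtimes\mathfrak S_s$, so $H/H_0$ is finitely generated.

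We first construct a function that is invariant under $H_0$. The hypersurfaces $E_n$, $n\geq0$, are all defined over a finitely generated field of definition of $X$, $f$ and $E$. Hence the functions whose divisor on $X$ is a combination of them form a group of infinite rank modulo $k^\times$. Only finitely many valuations of type $2$ lie outside $\Hyp(X)$, so this group contains a non-constant $u$ with $v(u)=0$ for all $v$ of type $2$.

Let $h\in H_0$. Since $h$ permutes the valuations of type $2$ and fixes those of type $1$, Lemma~\ref{lem:torsion} gives $(h\cdot u)/u\in T$. With $P$ as in Lemma~\ref{lem:exponent}, the function $\psi=P\cdot u$ satisfies
\[
\frac{h\cdot\psi}{\psi}=P\cdot\frac{h\cdot u}{u}=1\qquad\text{for all }h\in H_0.
\]
The sequence $E_n(u)$ is non-zero and vanishes for large $n$. The sequence $E_n(\psi)$ is its convolution with the coefficients of $P$, and looking at the last non-zero terms shows that it is non-zero too. As $K^{H_0}$ is $f$-invariant, every $E_n$ is non-trivial on $K^{H_0}$.

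Let $Y_0$ be a normal projective model of $K^{H_0}$. We have just seen that no $E_n$ dominates $Y_0$. For large $n$, the hypersurface $E_n$ meets a fixed open set on which $X\dashrightarrow Y_0$ is a flat morphism, so it dominates a hypersurface $D_n\subset Y_0$. Each hypersurface of $Y_0$ arises in this way for only finitely many $n$. The $D_n$ are invariant under $H$ and are defined over one finitely generated field. Lemma~\ref{lem:invariant}, applied to the action of $H/H_0$ on $Y_0$, gives a function $\varphi\in K^H$ with a zero or a pole along some $D_n$. Then $E_n(\varphi)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lox}]
By Section~\ref{subsec:cube} there is a valuation $E$ of type $1$. Take $H$ and $\varphi$ as in Proposition~\ref{prop:function} and let $Y$ be a model of the $f$-invariant field $K^H$. By Lemma~\ref{lem:torsion}, $\varphi$ is not $f$-periodic. So $\dim(Y)>0$ and $f_Y$ has infinite order. If $f$ is primitive, then $K/K^H$ is a finite extension, and hence $H$ is finite.
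\end{proof}

\subsection{Abelian groups}

\begin{proof}[Proof of Corollary~\ref{cor:abelian}]
Let $f\in G$ be not pseudo-regularizable, let $H$ be given by Theorem~\ref{thm:lox}, and put $H_f=H\cap G$ and $K_f=K^{H_f}$. Then $\langle f\rangle\times H_f$ has finite index in $G$, the field $K_f$ is $G$-invariant, and $f$ has infinite order on it.

(1) The distance in Proposition~\ref{prop:criterion} is subadditive. So if each of finitely many generators of the abelian group $G$ is pseudo-regularizable, then so is $G$. Otherwise we take for $Y$ a model of some $K_f$.

(2) Let $r$ be the rank of $G$. Choose inductively non-trivial elements $f_1,\dots,f_r$ with $f_i\in H_{f_1}\cap\dots\cap H_{f_{i-1}}$. The subgroups $H_{f_i}$ then span independent hyperplanes of $G\otimes\R$. So for each $i$, some element of $G$ has infinite order on $K_{f_i}$ and acts trivially on $K_{f_j}$ for all $j\neq i$. It follows that no $K_{f_i}$ is algebraic over the compositum of the others. This shows that $r\leq d$, and that if $r=d$, then each $K_{f_i}$ is the function field of a smooth projective curve. In that case $G$ acts by automorphisms on the product of these curves, and on its normalization in $K$, which is a contradiction.

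In characteristic zero, consider the commuting transformations $(y,x)\mapsto(y+e_i,y_ix)$ of $\mathbb A^{d-1}\times\p^1$, where $e_1,\dots,e_{d-1}$ is the standard basis. They generate a group $\Z^{d-1}$. The $n$-th power of any non-trivial element contracts at least $n$ hypersurfaces of the form $\{y_i=c\}$, so this element is not pseudo-regularizable.
\end{proof}

\section{Transformations with simple spectrum}\label{sec:simple}

The idea is to define $d-1$ characters of $\cent(f)$ by comparing the degrees of $gf^n$ with those of $f^n$, and to show that they control the degree of $g$. We write $a_n\asymp b_n$ if $a_n/b_n$ stays between two positive constants.

\subsection{A four point inequality}
Our only tool is the following classical consequence of the Hodge index theorem.

\begin{lemma}\label{lem:ptolemy}
Let $\Theta$ be a product of $d-2$ big and nef classes, and write $(AB)=A\cdot B\cdot\Theta$. For all big and nef classes $A,B,C,D$,
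\[
\sqrt{(AB)(CD)}\leq\sqrt{(AC)(BD)}+\sqrt{(AD)(BC)}.
\]
\end{lemma}

\begin{proof}
By the Hodge index theorem, these numbers are the products of four vectors in the positive cone of a Minkowski space. Adding to the vectors components in four new, mutually orthogonal, negative directions makes them isotropic without changing the six mutual products. They then have the form $s(1,x)$ with $s>0$ and $|x|=1$, and the product of two of them is $ss'|x-x'|^2/2$. The claim is now Ptolemy's inequality.
\end{proof}

\subsection{Characters of the centralizer}
From now on $f$ has simple spectrum, that is, $\lambda_p^2>\lambda_{p-1}\lambda_{p+1}$ for $1\leq p\leq d-1$. Choose $\theta<1$ with $\theta^2\lambda_p^2>\lambda_{p-1}\lambda_{p+1}$ for all these $p$.

\begin{lemma}\label{lem:cross}
For all $g,h\in\Bir(X)$ and $1\leq p\leq d-1$,
\[
\frac{\deg_p(gf^nh)\deg_p(f^n)}{\deg_p(gf^n)\deg_p(f^nh)}=1+O(\theta^n).
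\]
\end{lemma}

\begin{proof}
Put $A=(f^n)^*L$, $A'=(f^n)^*g^*L$, $B=L$, $B'=(h^{-1})^*L$, and
\[
m(i,j)=A^{p-i}\cdot A'^{\,i}\cdot B^{d-p-j}\cdot B'^{\,j}.
\]
The quotient in the statement is $m(p,d-p)\,m(0,0)/\bigl(m(p,0)\,m(0,d-p)\bigr)$. There is a constant $c$, independent of $n$, such that $cA-A'$, $cA'-A$, $cB-B'$ and $cB'-B$ are effective. Hence $m(i,j)\asymp\deg_p(f^n)$.

For $0\leq i<p$ and $0\leq j<d-p$, take $\Theta=A^{p-1-i}A'^{\,i}B^{d-p-1-j}B'^{\,j}$. In the same way $(AA')\asymp\deg_{p+1}(f^n)$ and $(BB')\asymp\deg_{p-1}(f^n)$. Lemma~\ref{lem:ptolemy}, used twice, gives
\[
\Bigl|\sqrt{m(i,j)\,m(i+1,j+1)}-\sqrt{m(i+1,j)\,m(i,j+1)}\Bigr|\leq\sqrt{(AA')(BB')}.
\]
The right hand side is $O(\theta^n\deg_p(f^n))$. Therefore
\[
\frac{m(i,j)\,m(i+1,j+1)}{m(i+1,j)\,m(i,j+1)}=1+O(\theta^n),
\]
and we conclude by taking the product over all $i$ and $j$.
\end{proof}

For $g=h=f$, the lemma says that the second differences of $\log\deg_p(f^n)$ decay exponentially. Hence
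\begin{equation}\label{eq:growth}
\deg_p(f^n)\asymp\lambda_p^n.
\end{equation}
This estimate is known. It is proved in \cite{BFJ} for surfaces, in \cite{DF} for $p=1$, and for all $p$ by Fei Hu \cite{Hu}, who also obtains it from the exponential convergence of successive ratios.

For $h=f$, the lemma shows that the limit
\[
\chi_p(g)=\lim_{n\to\infty}\frac{\deg_p(gf^n)}{\deg_p(f^n)}
\]
exists and is positive. If $h$ commutes with $f$, the lemma gives $\chi_p(gh)=\chi_p(g)\chi_p(h)$. We obtain a homomorphism
\[
\chi=(\log\chi_1,\dots,\log\chi_{d-1})\colon\cent(f)\longrightarrow\R^{d-1}.
\]
It is non-zero, since $\chi_1(f)=\lambda_1>1$. The same formula gives $\chi_0=\chi_d=1$.

\subsection{The characters bound the degree}
The next proof works with mixed degrees of positive and negative iterates, a technique developed by Junyi Xie \cite{Xi}.

\begin{proposition}\label{prop:degree}
There is a constant $c$, depending only on $f$ and $L$, such that for all $g\in\cent(f)$,
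\[
\deg_1(g)\leq c\sum_{p=1}^{d}\frac{\chi_p(g)}{\chi_{p-1}(g)}.
\]
\end{proposition}

\begin{proof}
For big and nef classes $P$ and $Q$, put $\nu(a,b)=P^a\cdot Q^b\cdot L^{d-a-b}$ and, for $a+b\leq d-2$,
\[
\rho(a,b)=\frac{\nu(a,b)\,\nu(a+1,b+1)}{\nu(a+1,b)\,\nu(a,b+1)}.
\]
Lemma~\ref{lem:ptolemy} for the classes $P,Q,L,L$ and $\Theta=P^aQ^bL^{d-2-a-b}$ gives $\rho(a,b)\leq4$. So for $a+b\leq d$,
\begin{equation}\label{eq:rectangle}
\frac{\nu(a,b)\,\nu(0,0)}{\nu(a,0)\,\nu(0,b)}=\prod_{i<a,\ j<b}\rho(i,j)\leq4^{ab}.
\end{equation}

Now take $P=(f^n)^*L$ and $Q=(f^{-n})^*L$. In what follows, the constants $c_i>0$ depend neither on $n$ nor on $g$. For $(a,b)=(p,d-p)$, the left hand side of \eqref{eq:rectangle} equals $L^d\deg_p(f^{2n})/\deg_p(f^n)^2$, which is bounded below by \eqref{eq:growth}. Every $\rho(i,j)$ occurs in one of these products, and all factors are at most $4$. Hence $\rho(i,j)\geq c_1$ for all $i,j$. By \eqref{eq:rectangle} again,
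\begin{equation}\label{eq:lower}
\nu(p-1,d-p)\geq c_2\deg_{p-1}(f^n)\deg_p(f^n)\qquad(1\leq p\leq d).
\end{equation}

Put $M=g^*L$ and, for $a+b\leq d-1$,
\[
e(a,b)=\frac{M\cdot P^a\cdot Q^b\cdot L^{d-1-a-b}}{\nu(a,b)}.
\]
For $a+b\leq d-2$ and $\Theta$ as above, Lemma~\ref{lem:ptolemy} gives
\[
(ML)(PQ)\leq2(MP)(LQ)+2(MQ)(LP),
\]
which reads $\rho(a,b)\,e(a,b)\leq2e(a+1,b)+2e(a,b+1)$. Starting at $(0,0)$ and iterating, we get
\begin{equation}\label{eq:sum}
\deg_1(g)=L^d\,e(0,0)\leq c_3\sum_{p=1}^de(p-1,d-p).
\end{equation}

It remains to bound the numerator of $e(p-1,d-p)$. We pull it back by $g^{-1}$ and apply \eqref{eq:rectangle} to the classes $(g^{-1})^*P$ and $(g^{-1})^*Q$:
\begin{align*}
M\cdot P^{p-1}\cdot Q^{d-p}&\leq c_4\deg_{p-1}(f^ng^{-1})\deg_{d-p}(f^{-n}g^{-1})\\
&=c_4\deg_{p-1}(g^{-1}f^n)\deg_p(gf^n).
\end{align*}
Together with \eqref{eq:lower}, this gives $\limsup_n e(p-1,d-p)\leq c_5\,\chi_{p-1}(g^{-1})\chi_p(g)$. We conclude by letting $n$ tend to infinity in \eqref{eq:sum}.
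\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
We claim that $\chi$ is constant on every irreducible algebraic family of elements of $\cent(f)$. Let $\gamma$ be the generic member. It is defined over an algebraically closed extension of $k$, over which $\chi$ is still a homomorphism. Every member $g$ satisfies $\deg_p(g^{\pm1}f^n)\leq\deg_p(\gamma^{\pm1}f^n)$ for all $n$. So $\chi_p(g)^{\pm1}\leq\chi_p(\gamma)^{\pm1}$ for both signs, which proves the claim.

By Proposition~\ref{prop:degree}, the preimage under $\chi$ of a bounded set has bounded degree, so it is covered by finitely many such families. The image of $\chi$ is therefore discrete, and isomorphic to $\Z^r$ with $1\leq r\leq d-1$.

The kernel $N$ has bounded degree, so it is Zariski dense in an algebraic group $\overline N\subset\Bir(X)$. This group commutes with $f$, and its image under $\chi$ is finite by the claim, hence trivial. Thus $N=\overline N$.

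Let $e$ be the dimension of a general orbit of $N$. The transformation $f$ permutes the fibers of the rational quotient $X\dashrightarrow Y$ by the identity component $N^0$. The graph of $f^n$ over a general orbit $N^0x$ is the orbit of $(x,f^n(x))$ under the diagonal action of $N^0$, so its degree is bounded independently of $n$. By the product formula, at least $e$ exponents of $f$ equal $1$, and hence $e\leq1$. If $N$ is infinite, then $e=1$. In this case one exponent equals $1$, and $f$ is not primitive since $\dim(Y)=d-1>0$.
\end{proof}

\section{General Cremona transformations}\label{sec:general}

Let $k_0\subset\C$ be a countable algebraically closed field over which $\sigma$ is defined. We call $A\in\PGL_{d+1}(\C)$ \emph{generic} if it lies in no proper closed subset defined over $k_0$. The group $\Aut(\C/k_0)$ permutes the generic elements transitively, so an algebraic statement that holds for one of them holds for all. We work with $f=\sigma A$, which is conjugate to $A\sigma$.

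The non-regularizability of such transformations was studied in \cite{CDX}. As in the work of Jacob Palis and Jean-Christophe Yoccoz on diffeomorphisms \cite{PY}, we will linearize the centralizer at an attracting fixed point. Recall that a birational transformation of $\p^d_\C$ is a local isomorphism outside the union of the hypersurfaces it contracts.

\subsection{Fixed points}
A fixed point of $f$ is \emph{regular} if $f$ is a local isomorphism there.

\begin{lemma}\label{lem:fixed}
Let $A$ be generic. The eigenvalues of $f$ at a regular fixed point are multiplicatively independent, and the Jacobian determinants at two distinct regular fixed points are distinct.
\end{lemma}

\begin{proof}
The pairs $(A,x)$, where $x$ is a regular fixed point of $\sigma A$, are given by the condition $A(x)=\sigma^{-1}(x)$ with $x$ in an open subset of $\p^d$. They form an irreducible variety of the same dimension as $\PGL_{d+1}$. So do the triples $(A,x,x')$ with two distinct regular fixed points. If $A$ is generic, any such pair or triple is therefore a generic point over $k_0$. The first claim follows because the derivative at $x$ can be prescribed arbitrarily. For the second, precompose $A$ with a homothety of ratio $a$ centered at $x$, in an affine chart for which $x'$ is at infinity. The two determinants get multiplied by $a^d$ and $a^{-1}$, so their quotient is not constant.
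\end{proof}

\subsection{A linearization}
Let $\mathcal E$ be the finite non-empty set of irreducible hypersurfaces contracted by $\sigma^{-1}$, or equivalently by $f^{-1}$. Let $\mathcal W$ be the set of images of the irreducible hypersurfaces contracted by $\sigma$, or equivalently by $f$. Choose an affine chart with coordinates $z_1,\dots,z_d$ such that:
\begin{enumerate}
\item[(a)] each $E\in\mathcal E$ has an equation $e_E$ with $e_E(0)=1$ and $\partial_ie_E(0)\neq0$ for all $i$, and the point $q=\sigma^{-1}(0)$ lies in the chart;
\item[(b)] each $W\in\mathcal W$ meets $(\C^\times)^d$;
\item[(c)] the numbers $|\partial_1e_E(0)|$, for $E\in\mathcal E$, are distinct.
\end{enumerate}
Conditions (a) and (b) hold for general coordinates. Condition (c) can be added because $\partial_1e_E(0)/\partial_1e_{E'}(0)$ is not constant for $E\neq E'$: it tends to infinity as the origin approaches a general point of $E$. Comparing the constant and linear terms of the equations, we see that:
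\begin{itemize}
\item[($*$)] No non-zero vector field $\sum a_iz_i\partial_i$ is tangent to an element of $\mathcal E$, and no non-trivial diagonal matrix of finite order maps an element of $\mathcal E$ onto an element of $\mathcal E$.
\end{itemize}

Fix a polydisc $\Omega'$ centered at $0$ that meets every $E$ and every $W\cap(\C^\times)^d$, and put $\Omega=2\Omega'$. Choose a matrix $B$ such that $\Lambda=D\sigma(q)B$ is invertible and diagonal with distinct eigenvalues, and put $A_t(z)=q+tBz$. For small $t>0$, the map $\sigma A_t$ is a local isomorphism on $\overline\Omega$, sends it into $\Omega$, and has the form $t\Lambda z+O(t^2|z|^2)$. The maps $(t\Lambda)^{-n}(\sigma A_t)^n$ for the indices $n$ and $n+1$ differ by $O((Ct)^{n+1})$ on $\overline\Omega$, for some constant $C$. They converge to an injective map that linearizes $\sigma A_t$ and tends to the identity as $t\to0$.

This construction depends continuously on $A$ near $A_t$, and generic elements are dense. So there is a sequence of generic $A_j$ with the following properties. The map $f_j=\sigma A_j$ is a local isomorphism on $\Omega$ and sends $\Omega$ into itself. There are injective holomorphic maps $\kappa_j\colon\Omega\to\C^d$ and diagonal matrices $\Lambda_j$ with
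\[
\kappa_jf_j=\Lambda_j\kappa_j,\qquad\kappa_j\to\id\ \text{ uniformly},\qquad\Lambda_j\to0.
\]
We take $j$ large, so that $\kappa_j(\Omega)\supset\Omega'$, and we put $x_j=\kappa_j^{-1}(0)$. This is a regular fixed point of $f_j$.

\begin{lemma}\label{lem:types}
Let $A$ be generic. Every hypersurface contracted by $f$ or $f^{-1}$ is of type $1$. The elements of $\Hyp(\p^d)$ that are not of type $1$ are exactly the valuations of type $2$.
\end{lemma}

\begin{proof}
Take $f=f_j$. If $E$ is contracted by $f^{-1}$, it meets $\Omega$, so $f^nE\in\Hyp(\p^d)$ for all $n\geq0$. If $E$ is contracted by $f$, its image meets $\Omega$, so $f^nE\notin\Hyp(\p^d)$ for all $n\geq1$. Both statements hold for all generic $A$. They also hold for $f^{-1}$, which is linearly conjugate to $\sigma^{-1}A^{-1}$. This proves the first claim. It follows that each orbit not of type $1$ is contained in $\Hyp(\p^d)$ or disjoint from it.

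It remains to exclude a finite orbit in $\Hyp(\p^d)$. Let $D$ be its union. Since $\deg(\sigma)\geq2$, the pull-back of $D$ by $f$ has larger degree than $D$, so it contains a contracted hypersurface. Hence $D$ contains some $W\in\mathcal W$. For $j$ large, $\kappa_j(D\cap\Omega)$ thus contains a point $z\in(\C^\times)^d$, and with it all the points $\Lambda_j^nz$, $n\geq0$. By Lemma~\ref{lem:fixed}, distinct monomials have distinct eigenvalues under $\Lambda_j$. Looking at the terms with eigenvalues of largest modulus, we see that no non-zero convergent power series vanishes at $\Lambda_j^nz$ for all large $n$. This is a contradiction.
\end{proof}

\subsection{The centralizer}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix $E\in\mathcal E$. It is of type $1$, so we can take $H$ and $\varphi$ as in Proposition~\ref{prop:function}.

We first show that $H$ is finite. Otherwise $K^H$ has transcendence degree less than $d$, for every generic $A$. Take $f=f_j$ and use the coordinates $\kappa_j$. The formal vector fields at $x_j$ that kill $K^H$ form a non-zero $\Lambda_j$-invariant subspace, which is closed in the adic topology. By Lemma~\ref{lem:fixed}, each eigenspace of $\Lambda_j$ consists of fields $z^m\sum a_iz_i\partial_i$ with one fixed $m\in\Z^d$. Decomposing jets into eigenvectors, we find such a field in our subspace. So a non-zero field $\sum a_iz_i\partial_i$ kills $\varphi\circ\kappa_j^{-1}$, and is therefore tangent to $\kappa_j(E\cap\Omega)$. We normalize it by $\max|a_i|=1$ and let $j$ tend to infinity along a subsequence. The limit is tangent to $E$, which contradicts ($*$). Hence $\langle f\rangle$ has finite index in $\cent(f)$.

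Now let $g\in\cent(f)$. It maps the orbit of $E$ to an orbit of type $1$ with positive end in $\Hyp(\p^d)$, and such an orbit contains some $E'\in\mathcal E$. After composing $g$ with a power of $f$, we have $gE=E'$, and we must show that $g=\id$. There are integers $m\geq1$ and $n$ with $g^m=f^n$. Exchanging $(g,E,E')$ and $(g^{-1},E',E)$ if necessary, we may assume $n\geq0$. Applying $\Aut(\C/k_0)$, we obtain conjugates $g_j\in\cent(f_j)$ of $g$ with $g_jE=E'$ and $g_j^m=f_j^n$.

Since $g_j$ preserves the types, Lemma~\ref{lem:types} shows that it contracts only hypersurfaces of type $1$. None of these passes through $x_j$, since its whole orbit would then lie in $\Hyp(\p^d)$. So $g_j$ is a local isomorphism at $x_j$. The point $g_j(x_j)$ is a regular fixed point of $f_j$ with the same Jacobian determinant, and so $g_j(x_j)=x_j$ by Lemma~\ref{lem:fixed}. The germ $\kappa_jg_j\kappa_j^{-1}$ commutes with $\Lambda_j$, whose eigenvalues are multiplicatively independent. It is therefore a diagonal matrix $D_j$, and $D_j^m=\Lambda_j^n$.

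As $n\geq0$, the matrix $D_j$ maps $\Omega'$ into itself. By analytic continuation, it maps $\kappa_j(E\cap\Omega)\cap\Omega'$ into $\kappa_j(E'\cap\Omega)$. If $n>0$, then $D_j\to0$ and we get $0\in E'$, contrary to (a). So $n=0$. Along a subsequence, $D_j$ is then a constant matrix $D$ of finite order, and in the limit $D(E)=E'$. By ($*$) we have $D=\id$, and hence $g=\id$.
\end{proof}

\section{Further remarks and open questions}\label{sec:further}

\subsection{Sharpness}
The first example shows that the bound in Theorem~\ref{thm:simple} is optimal, and that the hypothesis of Theorem~\ref{thm:lox} cannot simply be dropped.

\begin{example}
The units of a totally real number field of degree $d$ act on its ring of integers, and hence by monomial transformations on $(\C^\times)^d$. The exponents of a unit are the absolute values of its conjugates \cite{FW}. By Dirichlet's theorem, the unit group has rank $d-1$ and contains an element $f$ whose exponents are distinct and such that no non-empty proper subset of them has product $1$. By the product formula, $f$ is primitive. Its centralizer in $\Bir(\p^d_\C)$ contains the unit group, so it is virtually $\Z^{d-1}$ by Theorem~\ref{thm:simple}.
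\end{example}

The second shows that primitivity alone does not make the centralizer virtually abelian.

\begin{example}
Let $X$ be a simple complex abelian fourfold whose endomorphism algebra is a totally indefinite quaternion algebra over a real quadratic field. Let $f$ be a central unit $\varepsilon>1$ of its endomorphism ring. The exponents of $f$ are $\varepsilon^2,\varepsilon^2,\varepsilon^{-2},\varepsilon^{-2}$. The fibers of an invariant fibration would be of general type, as are all proper subvarieties of a simple abelian variety. The iterates of $f$ would respect their pluricanonical embeddings, and the product formula would give an exponent equal to $1$. So $f$ is primitive. Its centralizer contains the unit group of a quaternion order, and hence a non-abelian free group.
\end{example}

\subsection{The remaining case}
Both examples come from algebraic groups. We have not been able to decide whether this is always so.

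\begin{question}
Let $f$ be a primitive birational transformation of a complex variety of dimension at least $2$, and assume that $\cent(f)$ is not virtually cyclic. Is $f$ conjugate to a finite quotient of an affine transformation of a torus or of an abelian variety?
\end{question}

By Theorem~\ref{thm:lox}, such an $f$ is pseudo-regularizable. A next step would be to show that it is regularizable. Our argument does not extend to the complexes $\CC^\ell(X)$ of \cite{LU} with $\ell\geq1$, because it relies on relations between divisors being given by rational functions.

\end{document}
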